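\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{propn}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[thrm]{Remark}
\numberwithin{equation}{section}

\title[Global solutions for KdV-type equations]{Global solutions for fully nonlinear KdV-type equations with small non-localised data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that real solutions of
\[
(\partial_t+\partial_x^3)u=F(u,u_x,u_{xx},u_{xxx})
\]
with small initial data in \(H^s(\R)\), \(s\) large, are global, remain small and satisfy global spacetime bounds, provided the equation is reversible, is defocusing and has no \(uu_x\) term. Reversibility may be replaced by finitely many conditions on the Taylor coefficients of \(F\). Neither spatial decay nor an exact conservation law is assumed. This establishes the global well-posedness conjecture of Ifrim-Tataru for a class of equations with no phase rotation symmetry, with quadratic terms, and with an inflection point in the dispersion relation. The proof rests on a family of interaction Morawetz estimates that remains coercive at zero frequency.
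\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the long time behaviour of solutions to
\begin{equation}\label{eq:pde}
\left\{\begin{array}{l}(\partial_t+\partial_x^3)u=F(u,u_x,u_{xx},u_{xxx})\qquad u\colon\R\times\R\to\R\vspace{0.2cm}\\ u(0)=\varphi\end{array}\right.
\end{equation}
where \(F\) is smooth and vanishes to second order at the origin. The data will be small in \(H^s(\R)\) and need not have any further decay.

The local theory is well developed. For polynomial \(F(u,u_x,u_{xx})\), Kenig-Ponce-Vega \cite{KPV} constructed solutions in weighted spaces. Harrop-Griffiths replaced the weights by a summability condition \cite{HG1}, and then showed in \cite{HG2} that \(H^s\) suffices when \(F\) has no \(uu_{xx}\) term, a term known to be an obstruction from work of Pilod \cite{P}. Akhunov-Ambrose-Wright \cite{AAW} treated fully nonlinear equations in \(H^7\).

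It is much less clear when these solutions are global. A typical equation of the form \eqref{eq:pde} has no conservation law, and in one dimension cubic terms are not perturbative over long times, however small the data. For localised data one can use pointwise decay, as was done for the mKdV in \cite{HN,GPR,HG3}. Data in \(H^s\) have no uniform rate of decay.

Ifrim-Tataru \cite{IT1,IT2} have conjectured that, nevertheless, one-dimensional dispersive equations with a defocusing cubic nonlinearity have global dispersive solutions for all small Sobolev data. They proved this for semilinear Schr\"odinger equations (\cite{IT1}, and \cite{IMT} with Martinez), for quasilinear Schr\"odinger equations \cite{IT3}, and for semilinear equations with more general dispersion \cite{IT4}. These results assume a phase rotation symmetry and a strictly convex dispersion relation.

The equation \eqref{eq:pde} has neither, and the inflection point of \(\xi^3\) is a serious matter. The mKdV is invariant under the scaling \(\varphi\mapsto\lambda\varphi(\lambda x)\), which makes any \(\varphi\in H^s\) small as \(\lambda\to0\). So the small data problem for \eqref{eq:pde} contains the \emph{large} data problem for the mKdV, subject to a perturbation that acts for infinite time and destroys its conservation laws.

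To state our result, we say that a monomial in \(u,u_x,\dots\) with \(p\) factors and a total of \(d\) derivatives has \emph{weight} \(p+d\), and we call it \emph{even} or \emph{odd} according to the parity of \(d\). We write \(F^{(p)}\) for the part of degree \(p\) in the Taylor series of \(F\), and \(\av{P}_\xi\) for the mean value of an expression \(P\) at \(u=\cos\xi x\). Our first hypothesis concerns long waves.
\begin{itemize}
\item[(H1)] The Taylor series of \(F\) contains neither \(uu_x\) nor any even monomial of weight at most \(8\).
\end{itemize}
The quadratic terms are then \(F^{(2)}=c_1uu_{xxx}+c_2u_xu_{xx}+c_3u_{xx}u_{xxx}\), and we define the even polynomial
\begin{equation}\label{defn:gamma}
\gamma(\xi)=\frac{8}{\xi^{2}}\av{u_xF^{(3)}}_\xi+\frac{2c_2^2-7c_1c_2-c_1^2}{6}\xi^2+\frac{(9c_1+2c_2)c_3}{6}\xi^4-\frac{2c_3^2}{3}\xi^6.
\end{equation}
Note that \(\gamma(0)\) is the coefficient of \(u^2u_x\). The other two hypotheses are the analogues of those in \cite{IT2}.
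\begin{itemize}
\item[(H2)] (Conservative) \(\av{uF^{(3)}}_\xi=0\) for all \(\xi\neq0\).
\item[(H3)] (Defocusing) \(\gamma(\xi)>0\) for all \(\xi\in\R\).
\end{itemize}

\begin{thrm}\label{thrm:main}
There is an absolute constant \(s_0\) with the following property. Suppose \(F\) satisfies \textup{(H1)--(H3)} and \(s\geq s_0\) is an integer. If \(\|\varphi\|_{H^s}\) is sufficiently small, then the solution of \eqref{eq:pde} is global and satisfies
\begin{gather}
\|u\|_{L^\infty(\R,H^s)}\lesssim\|\varphi\|_{H^s},\label{est:main1}\\
\|u\|_{L^{10}(\R^2)}^5+\|u_x\|_{L^6(\R^2)}^3+\|uu_{xxx}-u_xu_{xx}\|_{L^2(\R^2)}\lesssim\|\varphi\|_{H^s}^2.\label{est:main2}
\end{gather}
In particular, \(\|u(t)\|_{L^\infty}\to0\) as \(t\to\pm\infty\).
\end{thrm}

Here ``the solution'' is the unique one in \(C_tH^7\) given by \cite{AAW}. The required smallness and the implicit constants depend on \(s\) and \(F\).

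The equation is \emph{reversible} if it is invariant under \((t,x)\mapsto(-t,-x)\). All monomials of \(F\) are then odd, so (H2) and the second half of (H1) hold automatically.

\begin{cor}
The conclusions of Theorem \ref{thrm:main} hold for every reversible, defocusing equation \eqref{eq:pde} with no \(uu_x\) term.
\end{cor}

Some examples follow. The first belongs to the class studied in \cite{HG2}.

\begin{center}\renewcommand{\arraystretch}{1.4}
\begin{tabular}{l|l}
\textbf{Equation}&\(\gamma(\xi)\)\\\hline
\(u_t+u_{xxx}=u_xu_{xx}+u^2u_x+u_xu_{xx}^2\)&\(1+\frac13\xi^2+\xi^4\)\\
\(u_t+(1+u)^3u_{xxx}=u^2u_x\)&\(1+\frac32\xi^2\)\\
\(u_t+\sinh(u_{xxx})=u^2u_x\)&\(1+\frac12\xi^8\)
\end{tabular}
\end{center}

The outline of the proof is due to Ifrim-Tataru \cite{IT1,IT3}. One builds corrected density-flux identities, inserts them in interaction Morawetz functionals of the type introduced in \cite{CKSTT,PV}, and uses the resulting bilinear and \(L^6\) bounds to control the errors. Approximate conservation laws for perturbations of the KdV go back to Kodama \cite{K}.

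We add two ingredients. The first is a coercive identity at zero frequency (Lemma \ref{lem:mkdv}). Tao's monotonicity formula for the gKdV \cite{T}, see also \cite{D}, compares the motion of the mass and the energy. We instead pair the mass with the \(H^2\) conservation law of the mKdV, and find that a local correction turns the result into a sum of squares. The second is an algebraic substitute for frequency localisation. The bilinear expressions that we control are exactly those needed to move two derivatives from one factor of a product to another. This reduces the sextic terms to their mean values at \(u=\cos\xi x\), and it also absorbs the loss of derivatives caused by the fully nonlinear terms.

Section \ref{sect:est} contains this calculus. For equations without quadratic terms, we construct the densities in Section \ref{sect:cons} and prove the a priori estimate in Section \ref{sect:mor}. In Section \ref{sect:pf} we remove the quadratic terms and deduce Theorem \ref{thrm:main}.

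\begin{rk}
The KdV and the focusing mKdV have solitons that are arbitrarily small in \(H^s\), so \eqref{est:main2} can fail if we allow \(uu_x\) or drop (H3). Some restriction on even terms is also needed. Proposition \ref{propn:counter} shows that \eqref{est:main1} fails for \(F=6u^2u_x+u^4\), so hypotheses on the quadratic and cubic terms alone do not suffice. We do not claim that the number \(8\) in (H1) is optimal. Our count of derivatives is crude and gives a large value of \(s_0\).
\end{rk}

\section{Differential polynomials and estimates}\label{sect:est}

\subsection{Definitions}
We write \(u_k=\partial_x^ku\), so that \(u_0=u\). For a list \(\alpha=(\alpha_1\geq\dots\geq\alpha_p)\) of non-negative integers let \(u_\alpha=u_{\alpha_1}\cdots u_{\alpha_p}\). A \emph{term} is an expression \(g\,u_\alpha\) with \(g\) a smooth function of \(u_0,\dots,u_3\). Its \emph{degree}, \emph{count}, \emph{weight} and \emph{excess} are, respectively,
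\[
p,\qquad|\alpha|=\sum\alpha_i,\qquad p+|\alpha|,\qquad\sum(\alpha_i-3)_+.
\]
A bound for one of these quantities for a finite sum refers to each of its terms. The \emph{order} of an expression is the largest \(k\) such that it depends on \(u_k\). By Taylor's theorem, a sum of terms can be written as a polynomial of degree at most \(10\) plus terms of degree at least \(11\), with no change in the excess. We always expand in this way.

The total \(x\)-derivative \(D\) raises the excess by at most \(1\). We write \(P\equiv P'\) if \(P-P'=Dq\) for a sum of terms \(q\). If \(G\) has order at most \(m-2\), then
\begin{equation}\label{eq:ibp}
G\,u_{m-1}^ru_m=\tfrac1{r+1}D(G\,u_{m-1}^{r+1})-\tfrac1{r+1}(DG)\,u_{m-1}^{r+1}.
\end{equation}
This integration by parts lowers the order, and for \(m\geq4\) it does not raise the excess.

\subsection{Balanced monomials}
For \(0\leq j<k\) define
\[
W_{jk}=u_ju_{k+2}-u_{j+2}u_k.
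\]
These expressions vanish at \(u=\cos\xi x\). We call \(u_\alpha\) \emph{balanced} if \(\alpha_1-\alpha_p\leq2\). If it is not, we set \(\alpha^\circ=(\alpha_2,\dots,\alpha_{p-1})\) and write
\begin{equation}\label{eq:step}
u_\alpha=u_{\alpha_1-2}\,u_{\alpha_p+2}\,u_{\alpha^\circ}+W_{\alpha_p,\alpha_1-2}\,u_{\alpha^\circ}.
\end{equation}
The passage from \(u_\alpha\) to the first monomial on the right is a \emph{step}. A step preserves the degree, the count and the number of odd entries. It does not raise the order, and it lowers \(\sum\alpha_i^2\). So finitely many steps lead to a balanced monomial \(u_{\alpha^*}\).

We call \(u_\alpha\) \emph{split} if its entries can be divided into two groups, each with sum at least \(2\). For \(p\geq5\) we have the following elementary facts.
\begin{itemize}
\item[(S1)] If \(u_\alpha\) is split then \(|\alpha^\circ|\geq2\). (If \(\alpha_p=0\), use the group that does not contain \(\alpha_1\).) Hence a step preserves the property of being split, as does \(D\).
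\item[(S2)] The only monomials of count \(d\geq4\) that are not split are \(u^{p-1}u_d\) and \(u^{p-2}u_1u_{d-1}\). Neither is balanced, and one or two integrations by parts turn them into split monomials. The only unbalanced monomial of count at most \(3\) is \(u^{p-1}u_3\equiv(1-p)u^{p-2}u_1u_2\).
\end{itemize}

\begin{lem}\label{lem:cos}~

a) A linear combination of balanced monomials of a fixed degree and count that vanishes at \(u=\cos x\) is zero.

b) Let \(P\) be a combination of monomials of a fixed degree \(p\in\{5,6\}\) and a fixed count \(d\geq5\). If \(p=6\), assume \(\av{P}_1=0\). Then there is a combination \(q\) of balanced monomials of degree \(p\) and count \(d-1\) such that \(P-Dq\) vanishes at \(u=\cos x\).
\end{lem}

\begin{proof}
a) A monomial with \(o\) odd entries takes the value \(\pm\cos^{p-o}x\sin^ox\), and these functions are linearly independent. So it suffices to show that balanced lists \(\alpha,\beta\) with the same degree, count and \(o\) are equal. If they are not, delete their common entries and pair the remaining ones according to parity. The sums agree, so there are pairs with \(\alpha_i\geq\beta_i+2\) and \(\beta_j\geq\alpha_j+2\). Then
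\[
\alpha_j\geq\alpha_i-2\geq\beta_i\geq\beta_j-2\geq\alpha_j,
\]
so \(\alpha_j=\beta_i\) is a common entry, a contradiction.

b) The homogeneous polynomials of degree \(p\) in \(\cos x,\sin x\) are the trigonometric polynomials with frequencies \(p,p-2,\dots,-p\). The value of \(P\) is one of these and has mean zero, automatically so if \(p=5\). It therefore has a primitive of the same kind and of opposite parity. This primitive is a combination of the functions \(\cos^{p-o}x\sin^ox\) with \(d-1-o\) even.

If \(o\leq d-1\), there is a monomial of count \(d-1\) with \(o\) odd entries, and hence a balanced one. The only other case is \(p=o=6\), \(d=5\). There we remove \(\sin^6x\) by subtracting a multiple of the constant \((\cos^2x+\sin^2x)^3\).
\end{proof}

\subsection{Estimates for monomials}
Fix an integer \(n\). Let \(K\) be the even integer in \([\frac85n,\frac85n+2)\) and let \(M=2K+100\). We assume that \(n\) exceeds a large absolute constant. In particular,
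\begin{gather}
\tfrac34(n+1)+\tfrac14M\leq K,\qquad\tfrac23(n+1)+\tfrac4{15}M\leq K,\label{num1}\\
4(\tfrac15M+2)-3\lfloor\tfrac13K\rfloor<n,\qquad\tfrac34(2n+24)\leq K,\qquad\tfrac17M+2\leq\tfrac13K,\label{num2}
\end{gather}
as one sees by comparing the coefficients of \(n\).

Let \(u\in C^1([0,T],H^\infty)\) and suppose that
\[
\eps=\|u\|_{L^\infty([0,T],H^n)}\leq1,\qquad\text{where }\|u\|_{H^n}^2=\sum_{k\leq n}\|u_k\|_{L^2_x}^2.
\]
Unless otherwise indicated, Lebesgue norms and double integrals are taken over \([0,T]\times\R\), and constants are independent of \(T\). We have \(\|u_k\|_{L^\infty}\lesssim\eps\) for \(k<n\).

Let \(\Lambda\) be the set of pairs \(0\leq j<k<n\) with \(j+k<K\). Let \(\mathcal C\) be the set of cubic monomials of order at most \(n+1\) with \(2\leq|\alpha|\leq K\). We measure dispersion by
\begin{equation}\label{defn:X}
\X^2=\sum_{(j,k)\in\Lambda}\|W_{jk}\|_{L^2}^2+\sum_{u_\alpha\in\mathcal C}\|u_\alpha\|_{L^2}^2+\|u^3u_1\|_{L^2}^2+\|u^5\|_{L^2}^2.
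\end{equation}
A term is \emph{admissible} if its order is at most \(n+1\), at most two of its entries are \(\geq n\), and its eleven largest entries (all of them, if \(p\leq11\)) have sum at most \(M\).

\begin{lem}\label{lem:mon}
Let \(u_\alpha\) be admissible, of degree \(p\leq11\).

a) (\(L^2\) estimate) Suppose \(p\geq4\), the weight is at least \(6\) and \(\alpha_2<n\). If \(p=4\), suppose also that \(|\alpha|\leq\frac45M\). Then \(\|u_\alpha\|_{L^2}\lesssim\eps\X\).

b) (Balancing) If \(p\geq8\), or if \(p\in\{6,7\}\) and \(u_\alpha\) is split, then
\[
\|u_\alpha-u_{\alpha^*}\|_{L^1}\lesssim\eps\X^2.
\]
If \(p=5\), \(u_\alpha\) is split and \(|\alpha|\leq2n+24\), then \(\|u_\alpha-u_{\alpha^*}\|_{L^1}\lesssim\X^2\).

c) (Balanced monomials) Suppose \(u_\alpha\) is balanced, \(p\geq6\), the weight is at least \(10\) and \(\alpha_1\leq K/3\). Then \(\|u_\alpha\|_{L^1}\lesssim\X^2\). If \(p\geq7\), the bound on \(\alpha_1\) is automatic, and if in addition the weight is at least \(11\), then \(\|u_\alpha\|_{L^1}\lesssim\eps\X^2\).
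\end{lem}

\begin{proof}
In parts (a) and (b) we have, by \eqref{num1},
\[
\alpha_1+\alpha_p\leq\alpha_1+\frac{|\alpha|-\alpha_1}{p-1}\leq K.
\]
So the factor \(W\) in \eqref{eq:step} has indices in \(\Lambda\), and its \(L^2\) norm is at most \(\X\). Also \(\alpha_p+2\leq\frac15M+2<n\), so a step does not increase the number of entries \(\geq n\). Thus the hypotheses persist at every step.

a) In each step all factors of \(u_{\alpha^\circ}\) can be placed in \(L^\infty\). We may therefore assume that \(u_\alpha\) is balanced, with entries at most \(\frac15M+2\).

For \(1\leq a\leq\frac15M+2\), let \(b=\min(a,\lfloor K/3\rfloor)\). Then \(u_b^3\in\mathcal C\), and \(4a-3b<n\) by \eqref{num2}. The Gagliardo-Nirenberg inequality in \(x\) gives
\[
\|u_a\|_{L^8}^4\lesssim\|u_b\|_{L^6}^3\|u_{4a-3b}\|_{L^\infty}\lesssim\eps\X.
\]
If no entry is \(0\), we conclude by H\"older's inequality. Otherwise all entries are at most \(2\). According as the count is at least \(2\), equal to \(1\) or equal to \(0\), the monomial is divisible by an element of \(\mathcal C\), by \(u^3u_1\) or by \(u^5\). In each case at least one factor is left over, and this supplies \(\eps\).

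b) For \(p\geq6\), part (a) applies to \(u_{\alpha^\circ}\) at each step. Indeed, its weight is at least \(6\) (by (S1) if \(p\leq7\)), it has at most one entry \(\geq n\), and if \(p=6\) its count is at most \(\frac45|\alpha|\). For \(p=5\) we have \(2\leq|\alpha^\circ|\leq\frac34|\alpha|\leq K\), so \(u_{\alpha^\circ}\in\mathcal C\).

c) For \(p\geq7\) we have \(\alpha_1\leq\frac17M+2\leq\frac13K\). If the count is at least \(4\), the monomial is split. From each group choose at most two entries with sum at least \(2\), and complete them to disjoint triples. This exhibits \(u_\alpha\) as a product of two elements of \(\mathcal C\) and \(p-6\) factors of size \(O(\eps)\).

If the count is \(3\), \(2\), \(1\) or \(0\), then \(u_\alpha\) is divisible by
\[
C\cdot u^3u_1,\qquad C\cdot u^5,\qquad u^3u_1\cdot u^5\qquad\text{or}\qquad u^5\cdot u^5
\]
respectively, where \(C\) is \(u^2u_2\) or \(uu_1^2\). These divisors have weight \(10\), so a factor is left over when the weight is larger.
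\end{proof}

\subsection{Multilinear estimates}

\begin{propn}\label{propn:multi}~

a) (Higher order terms) If \(P\) is a sum of admissible terms of degree at least \(7\) and weight at least \(11\), then
\begin{equation}\label{est:small}
\Big|\iint P\,dxdt\Big|\lesssim\eps\X^2.
\end{equation}

b) (Sextic terms) The estimate \eqref{est:small} also holds if \(P\) is a combination of admissible monomials of degree \(6\) and count at least \(5\) with \(\av{P}_\xi=0\) for all \(\xi\neq0\).

c) (Error terms) Let \(0\leq k\leq n\) and \(m=\max(k,12)\). Suppose \(P\) has degree at least \(5\), weight at least \(w\geq10\), order at most \(m+1\) and excess at most \(2k+9\). Then
\[
P=Dq+r,\qquad\|r\|_{L^1}\lesssim\X^2,
\]
where \(q\) is a polynomial, depending only on \(P\), of degree at least \(5\), weight at least \(w-1\), order at most \(m\) and count at most \(2k+30\).
\end{propn}

\begin{proof}
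An admissible term of degree at least \(11\) is bounded pointwise by a multiple of the product of the eleven factors with the largest entries. By Lemma \ref{lem:mon}(b),(c), its \(L^1\) norm is \(O(\eps\X^2)\). So we need only consider monomials. By (S2) we may assume, at the cost of a total derivative, that those of degree \(5\), \(6\) or \(7\) are split, or are balanced of count at most \(3\).

a) This now follows from Lemma \ref{lem:mon}(b),(c).

b) The part of \(P\) with count \(d\) has mean proportional to \(\xi^d\), so each such part has mean zero and may be treated separately. Take \(q\) from Lemma \ref{lem:cos}(b). Its monomials are balanced of count at least \(4\), hence split. So all monomials of \(P-Dq\) are split and admissible. Replace each by its balanced form, with an error \(O(\eps\X^2)\) in \(L^1\). The resulting polynomial still vanishes at \(u=\cos x\), so it is zero by Lemma \ref{lem:cos}(a).

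c) The bound on the excess makes every term admissible, and a monomial of degree \(p\) has count at most \(2k+9+3p\). Monomials of degree at least \(6\) are covered by Lemma \ref{lem:mon}(b),(c); for \(p=6\) the balanced form has entries at most \(\frac16(2n+27)+2\leq\frac13K\). For the quintic terms we repeat the proof of part (b), using the last statement of Lemma \ref{lem:mon}(b). The balanced monomials given by Lemma \ref{lem:cos}(b) have order at most \(\frac15(2k+23)+2\leq m\). These, together with the primitives arising from (S2), make up \(q\).
\end{proof}

\section{Approximate conservation laws}\label{sect:cons}

Removing the quadratic terms from \eqref{eq:pde} will produce a nonlocal transport term. In this section and the next we therefore study solutions \(u\in C^1([0,T],H^\infty)\) of
\begin{equation}\label{eq:red}
(\partial_t+\partial_x^3)u=F+Vu_x,\qquad V_x=R.
\end{equation}
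Here \(V(t,x)\) is bounded and continuous. The functions \(F,R\) of \(u_0,\dots,u_3\) are smooth, have degree at least \(3\), and contain no even monomials of weight at most \(8\). We assume that \(F\) satisfies (H2) and (H3), where now \(\gamma=8\xi^{-2}\av{u_1F^{(3)}}_\xi\). After multiplying \(u\) by a constant we may take \(\gamma(0)=6\). Then \(F-6u^2u_1\) has weight at least \(5\), and \(R\) has weight at least \(4\).

\subsection{The time derivative}
Define a derivation \(D_t\) and an operator \(\T\) by
\[
D_tu_i=D^i(F-u_3)+\sum_{l=1}^i\binom il(D^{l-1}R)\,u_{i+1-l},\qquad\T\rho=D_t\rho-R\rho.
\]
Pascal's rule gives \(\T D=DD_t\). On solutions of \eqref{eq:red} we have
\begin{equation}\label{eq:dt}
\partial_t\rho=\partial_x(V\rho)+\T\rho.
\end{equation}
Let \(A\) be the linear part of \(D_t\), so that \(Au_i=-u_{i+3}\). We record three properties.
\begin{itemize}
\item[(T1)] \(D_t\) and \(\T\) raise the excess by at most \(3\) and the weight by at least \(3\). The part that raises the weight by exactly \(3\) is the time derivative for the mKdV, \(u_t=-u_3+6u^2u_1\).
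\item[(T2)] The contributions of \(A\) and of the odd monomials in \(F,R\) reverse parity. Those of the even monomials raise the weight by at least \(8\).
\item[(T3)] If \(\rho\) has order at most \(m\), where \(m\geq12\), then \(\T\rho=G_1u_{m+3}+G_2u_{m+2}+G_3\), with \(G_1\) of order at most \(m\) and \(G_2,G_3\) of order at most \(m+1\). Two uses of \eqref{eq:ibp} reduce this to order \(m+1\), modulo the derivative of an expression of order at most \(m+2\).
\end{itemize}

\subsection{Construction of the densities}

\begin{propn}\label{propn:cons}
Let \(0\leq k\leq n\) and \(m=\max(k,12)\). There are sums of terms \(\rho_k,\Phi_k,r_k\) with
\begin{equation}\label{eq:cons}
\T\rho_k=D\Phi_k+r_k
\end{equation}
and the following properties.

a) (Structure) The expressions \(\rho_k-u_k^2\), \(\Phi_k-(u_{k+1}^2-2u_ku_{k+2})\) and \(r_k\) have degree at least \(4\), and \(r_k^{(4)}\) is a combination of products \(W_{ab}W_{a'b'}\). The weights of \(\rho_k,\Phi_k,r_k\) are at least \(2k+2\), \(2k+4\), \(10\). The orders of \(\rho_k,\Phi_k\) are at most \(m\), \(m+2\), and both have excess at most \(2k+30\).

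b) (Error estimate) \(\|r_k\|_{L^1}\lesssim\X^2\).

c) (Mean flux) For a function \(\kappa\) that does not depend on \(k\),
\begin{equation}\label{eq:meanflux}
\av{\Phi_k^{(4)}-3\xi^2\rho_k^{(4)}}_\xi=\xi^{2k}\big(\kappa(\xi)+\tfrac k8\gamma(\xi)\big).
\end{equation}
\end{propn}

\begin{proof}
We look for \(\rho_k=u_k^2+Q_k+\mu_5u^5+\mu_6u^6\) with \(Q_k\) quartic.

\textbf{Quartic terms.} Following Gelfand-Dikii \cite{GD}, we associate to a quartic polynomial \(P\) the symmetric polynomial \(\hat P(\zeta_1,\dots,\zeta_4)\) obtained by replacing \(u_\alpha\) with \(\zeta^\alpha\) and averaging over permutations. Then \(D\) and \(A\) act as multiplication by \(\sum\zeta_i\) and \(-\sum\zeta_i^3\). So \(P\equiv0\) exactly when \(\hat P\) vanishes on the hyperplane \(\Sigma=\{\sum\zeta_i=0\}\). On \(\Sigma\),
\[
\textstyle\sum\zeta_i^3=-3(\zeta_1+\zeta_2)(\zeta_1+\zeta_3)(\zeta_2+\zeta_3).
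\]
Also \(\av{P}_\xi=\frac38\hat P(Z)\), where \(Z=i\xi(1,1,-1,-1)\).

The quartic part of \(\T u_k^2\) is \(P_k=2u_kD^kF^{(3)}\). It has count at most \(2k+9\), and by (T3) it is equivalent to a polynomial of order at most \(m+1\). The restriction \(\hat P_k(\zeta,-\zeta,\eta,-\eta)\) is a symmetric polynomial in \(\zeta^2,\eta^2\). It vanishes when \(\zeta^2=\eta^2\), since \(\av{P_k}_\xi=2\xi^{2k}\av{uF^{(3)}}_\xi=0\). Hence
\[
\hat P_k(\zeta,-\zeta,\eta,-\eta)=(\zeta^2-\eta^2)^2S(\zeta^2,\eta^2),
\]
where \(S\) is symmetric, of degree at most \(m-1\) in each argument and of total degree at most \(k+2\). Only even monomials of \(F^{(3)}\) contribute. These have count at least \(6\), so \(S(0,0)=0\).

The same restriction for \(W_{ab}W_{a'b'}\) is \(\pm\frac16(\zeta^2-\eta^2)^2\) times the part of
\[
(\zeta^a\eta^b-\zeta^b\eta^a)(\zeta^{a'}\eta^{b'}-\zeta^{b'}\eta^{a'})
\]
that is even in each variable. For \(W_{l-1,l}W_{l,l+1}\) this part is \(-2(\zeta\eta)^{2l}\). For \(W_{ab}^2\) it is \(\zeta^{2a}\eta^{2b}+\zeta^{2b}\eta^{2a}\), less \(2(\zeta\eta)^{a+b}\) if \(a+b\) is even. So some combination \(B_k\) of
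\[
W_{ab}^2\quad(a<b<m,\ a+b\leq k+2),\qquad W_{l-1,l}W_{l,l+1}\quad(1\leq l\leq\tfrac k2+1)
\]
has the same restriction as \(P_k\). It has order at most \(m+1\), count between \(6\) and \(2k+8\), and satisfies \(\|B_k\|_{L^1}\lesssim\X^2\).

By symmetry, \(\hat P_k-\hat B_k\) is divisible on \(\Sigma\) by \(\sum\zeta_i^3\). The quotient is invariant under permutations, so it is the restriction of some \(\hat Q_k\). Thus
\begin{equation}\label{eq:quartic}
P_k+AQ_k=D\Phi_k^{(4)}+B_k
\end{equation}
for a quartic polynomial \(\Phi_k^{(4)}\). We treat each count separately, so \(Q_k\) has weight at least \(2k+2\) and count at most \(2k+6\).

Using \eqref{eq:ibp}, we choose \(Q_k\) so that the largest entry of each of its monomials is repeated. If \(Q_k\) has order \(m'\), then \(\hat Q_k(\tau,-\tau-\eta-\eta',\eta,\eta')\) has degree exactly \(2m'\) in \(\tau\). At these arguments \(\sum\zeta_i^3\) has degree \(2\) in \(\tau\), and \(\hat P_k-\hat B_k\) has degree at most \(2m+2\). Hence \(m'\leq m\), and by \eqref{eq:quartic} the order of \(\Phi_k^{(4)}\) is at most \(m+2\).

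\textbf{Terms of low weight.} By our choice of \(Q_k\), it has no monomial of count \(1\). So all monomials of \(\rho_k\) with weight at most \(6\) are even. By (T1) and (T2), all monomials of \(\T\rho_k\) with weight at most \(9\) are then odd. Those of degree \(p\geq5\) either have count \(1\), and are total derivatives, or have count \(3\) and \(p\in\{5,6\}\). The latter are equivalent to multiples of \(u^{p-3}u_1^3\). Since
\[
Au^p\equiv-\tfrac12p(p-1)(p-2)u^{p-3}u_1^3,
\]
they are cancelled by a suitable choice of \(\mu_5,\mu_6\). As \(\T(u_k^2+Q_k)\) has weight at least \(2k+5\), we have \(\mu_p=0\) if \(p<2k+2\).

\textbf{The remaining terms.} What is left of \(\T\rho_k\) has degree at least \(5\), weight at least \(\max(10,2k+5)\) and excess at most \(2k+9\). We lower its order to \(m+1\) by (T3) and apply Proposition \ref{propn:multi}(c). Placing all total derivatives in \(D\Phi_k\), and \(B_k\) and the remainder in \(r_k\), we obtain (a) and (b).

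\textbf{The mean flux.} Evaluate the symbols in \eqref{eq:quartic} at \(\zeta=Z+h(1,1,1,1)\). The symbol of each \(W\) contains a factor \(\zeta_i^2-\zeta_l^2=O(h)\), so \(\hat B_k=O(h^2)\). Also \(\sum\zeta_i=4h\) and \(\sum\zeta_i^3=-12\xi^2h+O(h^2)\). Therefore
\[
\hat P_k(\zeta)=4h\,(\hat\Phi_k^{(4)}-3\xi^2\hat Q_k)(Z)+O(h^2).
\]
On the other hand, \(\hat P_k=\frac12\sum_i\zeta_i^k(4h-\zeta_i)^k\hat F_i\), where \(\hat F_i\) is the symbol of \(F^{(3)}\) in the variables other than \(\zeta_i\). Since \(\zeta_i(4h-\zeta_i)=\xi^2+2hZ_i+O(h^2)\),
\[
\hat P_k(\zeta)=\xi^{2k}\Big(\hat P_0(\zeta)+4hk\,\xi^{-2}\,\widehat{u_1F^{(3)}}(Z)\Big)+O(h^2).
\]
Comparing the coefficients of \(h\) gives \eqref{eq:meanflux}.
\end{proof}

\subsection{Mixed densities}
For \(a<b\leq n\) there is a quadratic polynomial \(q_{ab}\) of order less than \(b\) such that \(u_au_b=Dq_{ab}\) if \(a+b\) is odd, and \(u_au_b=(-1)^{l-a}u_l^2+Dq_{ab}\) if \(a+b=2l\). In these two cases we define, respectively,
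\[
(\rho_{ab},\Phi_{ab},r_{ab})=\begin{cases}(Dq_{ab},D_tq_{ab},0),\\(Dq_{ab},D_tq_{ab},0)+(-1)^{l-a}(\rho_l,\Phi_l,r_l).\end{cases}
\]
Since \(\T D=DD_t\), these triples satisfy \eqref{eq:cons}. Parts (a) and (b) of Proposition \ref{propn:cons} hold for them with \(2k\) replaced by \(a+b\), with \(m=\max(b,12)\), and with quadratic parts
\begin{equation}\label{eq:linflux}
\rho_{ab}^{(2)}=u_au_b,\qquad\Phi_{ab}^{(2)}=u_{a+1}u_{b+1}-u_au_{b+2}-u_{a+2}u_b.
\end{equation}

\section{Interaction Morawetz estimates}\label{sect:mor}

The purpose of this section is to prove the following a priori estimate.

\begin{propn}\label{propn:apriori}
If \(u\) solves \eqref{eq:red} on \([0,T]\) and \(\eps\) is sufficiently small, depending only on \(n,F,R\), then
\[
\X\lesssim\eps^2,\qquad\eps\leq2\|u(0)\|_{H^n}.
\]
\end{propn}

For \((j,k)\in\Lambda\) define
\[
I_{jk}=\iint_{x<y}\big(\rho_{j+1}(x)\rho_k(y)+\rho_{k+1}(x)\rho_j(y)-2\rho_{j+1,k+1}(x)\rho_{jk}(y)\big)\,dxdy.
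\]
To leading order the integrand is \((u_{j+1}(x)u_k(y)-u_{k+1}(x)u_j(y))^2\). For densities \(\rho,\rho'\) with fluxes \(\Phi,\Phi'\), write \([\rho,\rho']=\Phi\rho'-\rho\Phi'\), and let
\[
J_{jk}=[\rho_{j+1},\rho_k]+[\rho_{k+1},\rho_j]-2[\rho_{j+1,k+1},\rho_{jk}].
\]
We differentiate \(I_{jk}\) using \eqref{eq:dt} and \eqref{eq:cons}. The contributions of \(V\) cancel, and we are left with \(\int J_{jk}\,dx\) and integrals of products \(r(x)\rho(y)\) and \(\rho(x)r(y)\). Each monomial of a density has order at most \(n\) and, by the bound on its excess, contains \(u_n\) at most twice. So every density is \(O(\eps^2)\) in \(L^\infty_tL^1_x\), and
\begin{equation}\label{est:J}
\Big|\iint J_{jk}\,dxdt\Big|\lesssim\eps^4+\eps^2\X^2.
\end{equation}
It remains to bound the left side from below. We note that \(J_{jk}\) has no quintic terms and has weight at least \(2(j+k)+8\). So weight \(10\) occurs only in \(J_{01}\).

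\subsection{The Airy equation}
Let \(v=u_j\), \(w=u_k\) and \(\omega=vw_1-v_1w\), so that \(D\omega=W_{jk}\). From \eqref{eq:linflux},
\[
J_{jk}^{(4)}=(v_2w-vw_2)^2-2(v_1w-vw_1)(v_3w-vw_3-v_1w_2+v_2w_1).
\]
In other words,
\begin{equation}\label{eq:J4}
J_{jk}^{(4)}=(D\omega)^2-2\omega D^2\omega\equiv3W_{jk}^2.
\end{equation}

\subsection{The mKdV}
The terms of weight \(10\) all have the same size under the mKdV scaling, so none of them is perturbative. We compute them exactly.

\begin{lem}\label{lem:mkdv}
The part \(J^0\) of \(J_{01}\) with weight \(10\) satisfies
\begin{equation}\label{eq:sos}
J^0\equiv3\big(W_{01}-\tfrac{21}4u^3u_1\big)^2+\tfrac32u^4u_2^2+\tfrac92u^2u_1^4+\tfrac{501}{16}u^6u_1^2+3u^{10}.
\end{equation}
\end{lem}

\begin{proof}
For \(k=0,2\), the part of \eqref{eq:cons} with weight \(2k+5<10\) is an exact conservation law for the mKdV. By construction its density is \(u^2\) if \(k=0\), and has the form \(u_2^2+\mu u^2u_1^2+\mu_6u^6\) if \(k=2\). The constants are unique, because \(A(u^2u_1^2)\not\equiv0\) and \(Au^6\not\equiv0\). So these are the classical laws, which can be checked by differentiation:
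\begin{align*}
\rho_0^0&=u^2,\qquad\Phi_0^0=u_1^2-2uu_2+3u^4,\qquad\rho_2^0=u_2^2+10u^2u_1^2+2u^6,\\
\Phi_2^0&=u_3^2-2u_2u_4-20u^2u_1u_3+16u^2u_2^2+20uu_1^2u_2+u_1^4\\
&\qquad-12u^5u_2+90u^4u_1^2+9u^8.
\end{align*}
We have \([\rho_1,\rho_1]=0\), \(q_{01}=\frac12u^2\) and \(q_{12}=\frac12u_1^2\). So, with \(f=-u_3+6u^2u_1\),
\[
J^0=\Phi_2^0\rho_0^0-\rho_2^0\Phi_0^0-2uu_1(u_1Df-u_2f).
\]
The quartic part is given by \eqref{eq:J4}. The parts of degree \(6\), \(8\) and \(10\) are
\[
-20u^4u_1u_3+13u^4u_2^2+40u^3u_1^2u_2-33u^2u_1^4,\qquad58u^6u_1^2-8u^7u_2,\qquad3u^{10}.
\]
Since \(u^3u_1^2u_2\equiv-u^2u_1^4\) and \(u^4u_1u_3\equiv4u^2u_1^4-u^4u_2^2\), we obtain
\[
J^0\equiv3W_{01}^2+33u^4u_2^2-153u^2u_1^4+114u^6u_1^2+3u^{10}.
\]
The same relations give \(u^3u_1W_{01}\equiv5u^2u_1^4-u^4u_2^2\). Hence
\[
3\big(W_{01}-\tfrac{21}4u^3u_1\big)^2\equiv3W_{01}^2+\tfrac{63}2u^4u_2^2-\tfrac{315}2u^2u_1^4+\tfrac{1323}{16}u^6u_1^2,
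\]
and \eqref{eq:sos} follows by subtraction.
\end{proof}

\subsection{The sextic terms}
For the other sextic terms we need only their mean values.

\begin{lem}\label{lem:mean}
If \(j+k\) is odd, then \(\av{J_{jk}^{(6)}}_\xi=\frac18\xi^{2(j+k+1)}\gamma(\xi)\). If \(j+k\) is even, then \(\av{J_{jk}^{(6)}}_\xi=0\).
\end{lem}

\begin{proof}
We evaluate everything on an approximate periodic travelling wave. Fix \(\xi\neq0\). The value of \(F^{(3)}\) at \(\cos\xi x\) contains only first and third harmonics, and by (H2) it is orthogonal to \(\cos\xi x\). We can therefore choose a third harmonic \(Y\) and a speed \(c=\xi^2+c'\delta^2\) such that \(U=\delta\cos\xi x+\delta^3Y\) satisfies
\[
-U_{xxx}+F^{(3)}[U]=cU_x+O(\delta^5).
\]
In this proof we truncate all densities and fluxes at degree \(4\), evaluate them at \(U\), and denote mean values by a bar.

We have \(W_{ab}[U]=O(\delta^4)\), so the quartic errors are \(O(\delta^8)\). The terms of degree at most \(4\) in \eqref{eq:cons} then give \(c\,\partial_x\rho=\partial_x\Phi+O(\delta^6)\) for each density. Thus \(\Phi-c\rho\) is constant up to \(O(\delta^6)\), and
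\[
\overline{[\rho,\rho']}=\bar\Phi\,\bar\rho'-\bar\rho\,\bar\Phi'+O(\delta^8).
\]
The right side is unchanged if we replace each flux \(\Phi\) by \(\Phi-3\xi^2\rho\). The harmonic \(Y\) affects the mean of a quadratic expression only at order \(\delta^6\). So by \eqref{eq:meanflux},
\[
\bar\rho_a=\tfrac12\delta^2\xi^{2a}+O(\delta^4),\qquad\bar\Phi_a-3\xi^2\bar\rho_a=\delta^4\xi^{2a}\big(\kappa+\tfrac a8\gamma\big)+O(\delta^6),
\]
and therefore
\[
\overline{[\rho_a,\rho_b]}=\tfrac1{16}(a-b)\,\xi^{2(a+b)}\gamma\,\delta^6+O(\delta^8).
\]
The first two brackets in \(J_{jk}\) thus contribute \(\frac18\xi^{2(j+k+1)}\gamma\delta^6\).

In the third bracket, \(Dq_{ab}\) has mean zero and \(D_tq_{ab}\) has mean \(O(\delta^6)\). So this bracket contributes \(O(\delta^8)\) if \(j+k\) is odd. If \(j+k=2l\), it contributes \(-2\overline{[\rho_{l+1},\rho_l]}+O(\delta^8)\), which cancels the first two.

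Finally, by \eqref{eq:J4} the mean of \(J_{jk}^{(4)}[U]\) is \(O(\delta^8)\). The coefficient of \(\delta^6\) that we have computed is therefore \(\av{J_{jk}^{(6)}}_\xi\).
\end{proof}

We next construct sums of squares with these mean values. Let
\[
E_2=\tfrac14(u^2u_2)^2+\tfrac34(uu_1^2)^2,
\]
so that \(\av{E_2}_\xi=\frac18\xi^4\). For \(l\geq3\), let \(E_l\) be a positive multiple of the square of a balanced cubic monomial of count \(l\), normalised so that \(\av{E_l}_\xi=\frac18\xi^{2l}\). Given a real polynomial \(\pi\), let \(E_l[\pi]\) be the sum of squares obtained by applying \(\pi(-D^2)\) to one factor of each cubic monomial before squaring. Its mean is \(\frac18\xi^{2l}\pi(\xi^2)^2\).

By (H3), \(\gamma_*=\min\gamma>0\). A non-negative even polynomial is the squared modulus of a real polynomial in \(i\xi\). So there are real polynomials \(\pi_1,\pi_2\) with
\[
\gamma(\xi)=\gamma_*+\pi_1(\xi^2)^2+\xi^2\pi_2(\xi^2)^2.
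\]
We define \(S_l=\gamma_*E_l+E_l[\pi_1]+E_{l+1}[\pi_2]\). Then
\begin{equation}\label{eq:Sl}
S_l\geq\gamma_*E_l,\qquad\av{S_l}_\xi=\tfrac18\xi^{2l}\gamma(\xi).
\end{equation}
As \(\gamma\) has degree at most \(8\), the monomials of \(S_l\) are admissible for \(l\leq K\). The part of \(S_2\) with count \(4\) is \(\gamma(0)E_2=\frac32u^4u_2^2+\frac92u^2u_1^4\), which is exactly the expression in \eqref{eq:sos}.

\subsection{Proof of Proposition \ref{propn:apriori}}
We first check that \(J_{jk}\) is equivalent to a sum of admissible terms. Its order is at most \(n+2\), and \(u_{n+2}\) occurs only linearly. Its excess is at most \(2K+60\), so any eleven entries of a term have sum at most \(M\).

Each term has at most two entries \(\geq n-1\). Indeed, in the first two brackets one factor has order at most \(\frac12K+3<n-1\), and the other has excess at most \(2n+30<3(n-4)\). In the third bracket each factor has excess at most \(K+31<2(n-4)\). So after we remove \(u_{n+2}\) by one use of \eqref{eq:ibp}, all terms are admissible. This does not alter mean values.

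Let \(l=j+k+1\). We apply Proposition \ref{propn:multi}(a) to the terms of degree at least \(7\) and weight at least \(11\). By Lemma \ref{lem:mean} and \eqref{eq:Sl}, Proposition \ref{propn:multi}(b) applies to the terms of count at least \(5\) in \(J_{jk}^{(6)}-S_l\) if \(l\) is even, and in \(J_{jk}^{(6)}\) if \(l\) is odd. Together with \eqref{eq:J4} and \eqref{eq:sos}, this shows that, up to an error \(O(\eps\X^2)\), the integral of \(J_{jk}\) equals that of
\[
\begin{cases}3(W_{01}-\frac{21}4u^3u_1)^2+S_2+\frac{501}{16}u^6u_1^2+3u^{10}&\text{if }l=2,\\3W_{jk}^2+S_l&\text{if }l\geq4\text{ is even},\\3W_{jk}^2&\text{if }l\text{ is odd}.\end{cases}
\]
Every even \(l\in[2,K]\) occurs, for instance for \((j,k)=(\frac l2-1,\frac l2)\). So by \eqref{est:J},
\begin{equation}\label{est:almost}
\sum_\Lambda\|W_{jk}\|_{L^2}^2+\|u^3u_1\|_{L^2}^2+\|u^5\|_{L^2}^2+\sum_{\substack{2\leq l\leq K\\l\text{ even}}}\iint E_l\lesssim\eps^4+\eps\X^2.
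\end{equation}

Now let \(u_\alpha\in\mathcal C\) have count \(l\). It has at most one entry \(\geq n\), so \(u_\alpha^2\) is admissible. We claim that \(\|u_\alpha\|_{L^2}^2\) is also bounded by the right side of \eqref{est:almost}.

\textbf{Case 1.} \(l=2\). Then \(u_\alpha^2\leq4E_2\).

\textbf{Case 2.} \(l\geq4\) is even. Then \(u_\alpha^2-cE_l\) has mean zero for some constant \(c\), and we apply Proposition \ref{propn:multi}(b).

\textbf{Case 3.} \(l\) is odd. Take a balanced cubic monomial \(u_\beta\) of count \(l-1\), and raise one of its entries by \(2\) to obtain \(u_{\beta'}\). Both are covered by the previous cases. Since \(\av{u_\beta u_{\beta'}}_\xi=-\xi^2\av{u_\beta^2}_\xi\neq0\), some \(u_\alpha^2-c\,u_\beta u_{\beta'}\) has mean zero. We apply Proposition \ref{propn:multi}(b) and Cauchy-Schwarz.

Hence \(\X^2\lesssim\eps^4+\eps\X^2\). As \(\X\) is finite, \(\X\lesssim\eps^2\) for small \(\eps\).

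Finally, \(\int\rho_k\,dx=\|u_k\|_{L^2_x}^2+O(\eps^4)\), and this integral changes by at most \(\|r_k\|_{L^1}\lesssim\eps^4\) on \([0,T]\). Summing over \(k\leq n\) gives \(\eps^2\leq\|u(0)\|_{H^n}^2+O(\eps^4)\), which completes the proof.\qed

\section{Proof of Theorem \ref{thrm:main}}\label{sect:pf}

We take \(n=s\), and let \(s_0\) be the absolute constant from Section \ref{sect:est}.

\subsection{The quadratic terms}
Let \(u\in C^1([0,T],H^\infty)\) be a solution of \eqref{eq:pde} that is small in \(L^\infty_tH^n\). We make three successive changes of variables. In each, \(u(t,x)\) is the old unknown, \(v(t,y)\) is the new one, and \(v_k=\partial_y^kv\).

\textbf{The term \(u_2u_3\).} Let \(\beta=c_3/3\), \(y=x+\beta u_1\) and \(v=u+\frac\beta2u_1^2\). This is a contact transformation, for which
\[
u_t=v_t,\quad u=v-\tfrac\beta2v_1^2,\quad u_1=v_1,\quad u_2=\frac{v_2}{1-\beta v_2},\quad u_3=\frac{v_3}{(1-\beta v_2)^3}.
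\]
So \(v\) solves an equation of the form \eqref{eq:pde} with quadratic coefficients \((c_1,c_2,0)\) and with the additional cubic terms
\begin{equation}\label{eq:new1}
\tfrac23c_3^2v_2^2v_3+\tfrac13c_2c_3v_1v_2^2+c_1c_3\big(vv_2v_3-\tfrac16v_1^2v_3\big).
\end{equation}

\textbf{The term \(uu_3\).} Now \(c_3=0\). Let \(\lambda=c_1/3\), \(\sigma=1+\lambda u\) and
\[
V=-\lambda\int_{-\infty}^x(F-F^{(2)})\,dx',\qquad\tau=\lambda\big(-u_2+c_1uu_2+\tfrac{c_2-c_1}2u_1^2\big)-V.
\]
Then \(\sigma_t=\tau_x\), so we may define \(y\) by \(dy=\sigma\,dx+\tau\,dt\) and set \(v=u\). We have \(v_t=u_t-\tau v_1\) and
\[
u_1=\sigma v_1,\quad u_2=\sigma^2v_2+\lambda\sigma v_1^2,\quad u_3=\sigma^3v_3+4\lambda\sigma^2v_1v_2+\lambda^2\sigma v_1^3.
\]
The equation for \(v\) contains the transport term \(Vv_1\), with \(V_y=-\lambda\sigma^{-1}(F-F^{(2)})\). Its quadratic part is \(b\,v_1v_2\), where \(b=c_2-c_1\). The additional cubic terms are
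\begin{equation}\label{eq:new2}
\tfrac23c_1^2v^2v_3+\big(\tfrac13c_1^2+c_1c_2\big)vv_1v_2+\tfrac16(c_1^2+c_1c_2)v_1^3.
\end{equation}

\textbf{The term \(u_1u_2\).} Let \(y=x\) and \(v=u-\frac b6u^2\). Then
\[
v_t+v_3=(1-\tfrac b3u)F-b\,u_1u_2+Vv_1.
\]
There are no quadratic terms left, and the additional cubic term is
\begin{equation}\label{eq:new3}
-\tfrac13(c_2-c_1)^2vv_1v_2.
\end{equation}

Each substitution expresses \(u_k\) as \(v_k\) plus terms of the same parity and of higher degree and weight. So the final equation has the form \eqref{eq:red}, and no even monomials of weight at most \(8\) appear in the new \(F\) or in \(R\). The terms \eqref{eq:new1}--\eqref{eq:new3} are odd, so (H2) is preserved.

The functional \(P\mapsto8\xi^{-2}\av{v_1P}_\xi\) sends \(v^2v_1\) to \(1\) and \(v_1^3\) to \(3\xi^2\), and in computing it we may replace \(v_{k+2}\) by \(-\xi^2v_k\). Its values on \eqref{eq:new1}--\eqref{eq:new3} are therefore
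\[
\tfrac16(9c_1+2c_2)c_3\xi^4-\tfrac23c_3^2\xi^6,\qquad-\tfrac12(c_1^2+c_1c_2)\xi^2,\qquad\tfrac13(c_2-c_1)^2\xi^2.
\]
So the function \(\gamma\) for the final equation is exactly \eqref{defn:gamma}, and (H3) holds.

Let \(v\) now denote the final unknown. The changes of variables have Jacobians close to \(1\). For \(k\leq n\), the difference \(v_k-u_k\) is a sum of terms in \(u\) of degree at least \(2\) and order at most \(n\), in which \(u_n\) occurs at most once. Hence \(\|v(t)\|_{H^n}\sim\|u(t)\|_{H^n}\).

Moreover, \(|u|\lesssim|v|+v_1^2\) and \(|u_1|\lesssim|v_1|\). The difference \(W_{01}[u]-W_{01}[v]\) consists of monomials in \(v,\dots,v_3\) of degree \(3\) or \(4\) and count at least \(3\), and a remainder of size \(O(|v|^5+|v_1|^3+|v_2|^3+|v_3|^3)\). So the left side of \eqref{est:main2}, taken over \([0,T]\times\R\), is bounded by a multiple of the quantity \(\X\) for \(v\).

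Proposition \ref{propn:apriori} now shows that there is \(\eps_1>0\), independent of \(T\), such that
\begin{equation}\label{eq:boot}
\|u\|_{L^\infty([0,T],H^s)}\leq\eps_1\quad\Longrightarrow\quad\text{\eqref{est:main1} and \eqref{est:main2} hold on }[0,T].
\end{equation}

\subsection{Local solutions}
We use the following theorem from \cite[Section 2]{AAW}. Let \(f(u_0,\dots,u_3)\) be smooth, with \(f(0)=0\) and \(|f_{u_3}|\) bounded below. Suppose \(f_{u_2}/f_{u_3}\) is the sum of a total derivative \(Dg(u_0,u_1,u_2)\) and a function vanishing to second order at \(0\). Then \(u_t=f\) has a unique solution in \(C([-T,T],H^7)\) for data in \(H^7\). The time \(T\) depends only on the norm of the data, and the solution depends continuously on the data.

Since our solutions are small, we may cut off \(F\) away from the origin so that \(|F_{u_3}|\leq\frac12\). The theorem then applies to \(f=F-u_3\), with \(g=-c_2u-c_3u_2\).

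We also need that data in \(H^\infty\) give solutions in \(C^1_tH^\infty\), which follows from the same construction. The solution in \cite{AAW} is a limit of smooth solutions of \(u_t+\eta u_4=f\) with mollified data, for which \(\|u\|_{H^7}+\eta\|u\|_{H^8}\) is uniformly bounded. For \(k\geq8\), the function \(w=u_k\) satisfies
\[
w_t+\eta\partial_x^4w=f_{u_3}w_{xxx}+(f_{u_2}+kDf_{u_3})w_{xx}+b_kw_x+h_k.
\]
Here \(b_k\) has order at most \(5\), while \(h_k\) has order and excess at most \(k\). Hence \(\|h_k\|_{L^2_x}\leq C(\|u\|_{H^{k-1}})\|u\|_{H^k}\).

The coefficient of \(\partial_x^iw\) on the right is bounded in \(W^{i,\infty}\). The ratio of the coefficients of \(w_{xx}\) and \(w_{xxx}\) has the primitive \(k\log|f_{u_3}|+\int_0^xf_{u_2}/f_{u_3}\). This primitive, its time derivative and \(\partial_tf_{u_3}\) are bounded. These are the hypotheses of the linear estimate in \cite[Section 4]{AAW}, which gives
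\[
\|w(t)\|_{L^2_x}\lesssim\|w(0)\|_{L^2_x}+\int_0^t\|h_k\|_{L^2_x}\,dt'
\]
uniformly in \(\eta\). Gronwall's inequality and induction on \(k\) prove the claim.

\subsection{Global solutions}
Suppose first that \(\varphi\in H^\infty\) and \(\|\varphi\|_{H^s}\ll\eps_1\). By \eqref{eq:boot} and continuity, \(\|u(t)\|_{H^s}\) remains below \(\eps_1\) for as long as the solution exists. So the solution extends to all \(t\geq0\) and satisfies \eqref{est:main1} and \eqref{est:main2} there. The reflection \((t,x)\mapsto(-t,-x)\) only changes the sign of the even part of \(F\). It therefore preserves (H1)--(H3), and the same conclusions hold for \(t\leq0\).

For general \(\varphi\in H^s\), we approximate in \(H^s\) by data in \(H^\infty\). The corresponding solutions converge to \(u\) in \(C_tH^7\) on each interval of local existence. The bounds pass to the limit by lower semicontinuity, so \(u\) is global and satisfies \eqref{est:main1} and \eqref{est:main2}.

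Finally, \(u\) is Lipschitz on \(\R^2\) by \eqref{est:main1} and the equation. A Lipschitz function in \(L^{10}(\R^2)\) tends to zero at infinity, so \(\|u(t)\|_{L^\infty}\to0\).\qed

\subsection{A quartic counterexample}
We close by showing that terms of degree greater than three cannot be arbitrary.

\begin{propn}\label{propn:counter}
Let \(F=6u^2u_x+u^4\), \(s\geq7\) and \(C>0\). There are \(\varphi\in C_c^\infty\), arbitrarily small in \(H^s\), for which the solution of \eqref{eq:pde} satisfies \(\|u(t)\|_{L^2_x}>C\|\varphi\|_{H^s}\) at some time.
\end{propn}

\begin{proof}
If \(u(t,x)=\delta w(\delta^3t,h\delta x)\), the equation becomes
\[
w_t+h^3w_{xxx}=6hw^2w_x+w^4.
\]
Take \(w(0)=\psi\in C_c^\infty\) with \(0\leq\psi\leq1\) and \(\psi=1\) on an interval. For \(h=0\) the solution is \(w^0=\psi(1-3t\psi^3)^{-1/3}\), so there is \(t_0<\frac13\) with \(\|w^0(t_0)\|_{L^2_x}>2C\|\psi\|_{L^2}\).

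For \(0<h\leq1\), the \(H^2\) energy estimate for \(z=w-w^0\) gives \(\frac d{dt}\|z\|_{H^2}^2\lesssim\|z\|_{H^2}^2+h^2\) on \([0,t_0]\), as long as \(\|z\|_{H^2}\leq1\). Smooth solutions of this semilinear equation persist while the \(H^2\) norm is bounded. So for small \(h\), the solution exists on \([0,t_0]\) and \(\|w(t_0)\|_{L^2_x}>2C\|\psi\|_{L^2}\).

Fix such an \(h\) and let \(\delta\to0\). The ratio of the \(L^2\) norms is unchanged by the scaling, while \(\|\varphi\|_{L^2}\to0\) and \(\|\varphi\|_{H^s}/\|\varphi\|_{L^2}\to1\).
\end{proof}

\end{document}
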